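\documentclass[12pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{definitions}[para]{Definitions}
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\newtheorem{corollary}[para]{Corollary}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\numberwithin{equation}{para}

\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\FF{\mathbb F}
\newcommand\HH{\mathbb H}
\newcommand\cala{\mathcal A}
\newcommand\calb{\mathcal B}
\newcommand\cald{\mathcal D}
\newcommand\call{\mathcal L}
\newcommand\caln{\mathcal N}
\newcommand\cals{\mathcal S}
\newcommand\calt{\mathcal T}
\newcommand\calu{\mathcal U}
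\newcommand\frakm{\mathfrak m}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\trdeg}{tr.deg}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Hyperbolic volumes, multiplicities and number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is shown that for every $V$ there is an $m$ such that no number $v\le V$ is the volume of more than $m$ hyperbolic $3$-manifolds. This answers a question of Gromov. It is deduced from a more precise result, which bounds the number of Dehn fillings of a cusped manifold whose volumes lie in a polynomially short interval. In particular, among the manifolds of volume at most $V$ whose trace fields have degree at most $D\ge2$, an interval of length $D^{-A}$ contains the volumes of at most $m$, where $A$ and $m$ depend only on $V$. The proof combines Runge's method for Diophantine equations with Ax's theorem on the exponential function.
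\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a question in the quantitative geometry of hyperbolic $3$-manifolds whose answer comes from number theory. I begin with some definitions and some history.

\begin{definitions}
Hyperbolic $3$-manifolds will be complete, orientable and of finite volume, and will be counted up to isometry. The {\it multiplicity} of a real number $v$ is the number of hyperbolic $3$-manifolds of volume $v$.

Let $M=\HH^3/\Gamma$. The {\it systole} of $M$ is the length of its shortest closed geodesic. Its {\it trace field} is the number field generated by the traces of the matrices in ${\rm SL}_2(\CC)$ that represent elements of $\Gamma$. A number $\mu>0$ is a {\it Margulis number} for $M$ if two elements of $\Gamma$ commute whenever there is a point of $\HH^3$ which both move by less than $\mu$.
\end{definitions}

Because of Dehn filling, a bound on volume leaves infinitely many hyperbolic $3$-manifolds, and one wants to know how well their invariants tell them apart. An example is the class of manifolds for which a given $\mu<\log3$ is not a Margulis number, which has bounded volume by work of Shalen \cite{bounds}. In \cite{shalen} he used a Diophantine theorem of Siegel and Mahler to show that, for $\mu=0.34$, only finitely many closed manifolds in this class have a given trace field. Jeon \cite{jeonheight} later showed that only finitely many manifolds have bounded volume and a trace field of bounded degree.

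For the most basic invariant, the volume itself, finiteness is due to J\o rgensen and Thurston \cite{thurston}: the set of volumes is well ordered, of type $\omega^\omega$, and each volume has finite multiplicity. Their argument gives no control of the multiplicities near an accumulation point. In his 1979 Bourbaki lecture on this work, Gromov \cite{gromov} asked whether the multiplicity is locally bounded. The motivating result of the present paper is that it is.

\begin{TheoremA}
For every $V>0$ there is an integer $m$ such that no number $v\le V$ is the volume of more than $m$ hyperbolic $3$-manifolds.
\end{TheoremA}

This reappears below as Theorem \ref{gromov}. The bound must depend on $V$, since covering space arguments give volumes $v\to\infty$ of multiplicity at least $v^{cv}$ (see \cite{hm}).

Gromov's question has been taken up in \cite{hm}, \cite{jeonnumber}, \cite[Question 1.3]{jeonclass} and \cite{jo}. Hodgson and Masai \cite{hm} found infinitely many volumes of multiplicity one. Jeon \cite{jeonnumber} proved boundedness for the Dehn fillings of a one-cusped manifold whose cusp shape is a quadratic irrationality. For the other one-cusped manifolds $N$, Jeon and Oh \cite{jo} used the Pila--Wilkie theorem \cite{pw} to show that the number of fillings with the same volume as $N(p,q)$ is $O_\epsilon((|p|+|q|)^\epsilon)$. Thus the question was open even for fillings of a single cusp.

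Theorem A rests on a more technical statement about Dehn fillings, which needs a little notation.

\begin{para}\label{coefficients}
Let $N$ be a hyperbolic $3$-manifold with $k$ cusps, each with a chosen homology basis. A {\it filling coefficient} is a $k$-tuple $s=(s_1,\dots,s_k)$ in which each entry is either a pair of coprime integers or the symbol $\infty$. The corresponding Dehn filling is denoted $N(s)$; a cusp with $s_j=\infty$ is left unfilled. I will write $|s_j|$ for the Euclidean norm of $s_j$, with $|\infty|=\infty$.
\end{para}

\begin{TheoremB}
For every cusped hyperbolic $3$-manifold $N$ there are constants $L$, $A$ and $m$ with the following property. Let $T\ge L$, and consider the filling coefficients $s$ whose finite entries all satisfy $L\le|s_j|\le T$. Then any interval of length $T^{-A}$ contains $\vol N(s)$ for at most $m$ of these coefficients.
\end{TheoremB}

This is contained in Theorem \ref{fillings}. The size $T$ of the coefficients can be replaced by an intrinsic quantity, either geometric or arithmetic.

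\begin{TheoremC}
For every $V>0$ there are constants $A$ and $m$ such that:
\begin{enumerate}
\item if $0<\epsilon\le1/2$, any subinterval of $[0,V]$ of length $\epsilon^A$ contains the volumes of at most $m$ hyperbolic $3$-manifolds of systole at least $\epsilon$; and
\item if $D\ge2$, any subinterval of $[0,V]$ of length $D^{-A}$ contains the volumes of at most $m$ hyperbolic $3$-manifolds whose trace fields have degree at most $D$.
\end{enumerate}
\end{TheoremC}

This is Theorem \ref{separation}. Its second assertion uses the height bound from Jeon's preprint \cite{jeonheight}; Theorems A and B and the first assertion do not. Consequences for Margulis numbers and for sums of volumes are given at the end of the paper. The constants are not made effective, and I do not determine which fillings have equal volumes; for one cusp there is a precise conjecture about this in \cite{jo}.

The idea of the proof of Theorem B is easiest to see when there is one cusp. By Neumann and Zagier \cite{nz} we have $\vol N(p,q)=\vol N-\pi^2/Q+O(Q^{-2})$, where $Q=Q(p,q)$ is a positive definite quadratic form. So the fillings of a given volume are lattice points on an analytic curve close to a large ellipse. Since an ellipse can carry arbitrarily many lattice points, the higher terms must be used.

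The proof has an arithmetic step and a geometric step. In the arithmetic step one takes $g$ lattice points on the same curve. They give $2g$ integers subject to $g-1$ analytic equations. The Taylor coefficients of these equations lie in a finitely generated ring which is independent of $g$, and their degrees in the generators grow linearly. When $g$ is large, a dimension count gives a fixed integer polynomial which is small, and hence zero, at the $2g$ integers. Carried to its end, this argument shows that if there are too many lattice points, then the volume is constant along an algebraic curve in the space of real filling coefficients. The geometric step shows that there is no such curve. It uses Ax's theorem \cite{ax}, the symplectic structure found by Neumann and Zagier, and the fact that cusp shapes lie in the upper half-plane.

With several cusps, the entries of $s$ may have wildly different sizes. I will deal with this by working in Robinson's asymptotic field, which is reviewed in Section \ref{field section}; the role of the algebraic curve is then played by a derivation of that field. The arithmetic step occupies Sections \ref{runge section} and \ref{derivation section}, and its outcome is Proposition \ref{derivations}. The geometric step is Proposition \ref{no curves}. They are combined in Section \ref{filling section} to prove Theorem B, and Theorems A and C are deduced in Section \ref{final section}.

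The dimension count is a form of Runge's method \cite{runge}. Auxiliary polynomials were applied to integer points on transcendental curves by Bombieri and Pila \cite{bombieri}, and near infinity by Wilkie \cite{wilkie}. Point counting over a valued field for the class of functions used here, the Noetherian functions, was studied by Binyamini, Cluckers and Novikov \cite{bcn}. The growth condition of Section \ref{runge section} is modeled on the weak completions of Monsky and Washnitzer \cite{mw}.

\section{Preliminaries}

\begin{para}
From now on hyperbolic $3$-manifolds are allowed to be disconnected, except where trace fields or Margulis numbers are mentioned. As volumes are bounded away from $0$, a bound on the volume bounds the number of components.

The letter $i$ always denotes $\sqrt{-1}$. The notation $f\asymp f'$ means that $f/f'$ lies between two positive constants depending only on the manifold $N$ under discussion. For vectors with two coordinates in any field, I will write
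$$\langle(p,q),(u,v)\rangle=pu+qv,\qquad\omega((p,q),(u,v))=pv-qu,\qquad(p,q)^\perp=(q,-p).$$
Thus $\omega(s^\perp,x)=\langle s,x\rangle$. If $s\ne0$, the solutions of $\langle s,x\rangle=0$ are the multiples of $s^\perp$.
\end{para}

\begin{para}\label{nz facts}
Let $N$ be a hyperbolic $3$-manifold with $k\ge1$ cusps, with suitably oriented homology bases. The hyperbolic structures on $N$ near the complete one are parametrized by the points $u=(u_1,\dots,u_k)$ of a polydisc $U$ centered at $0\in\CC^k$. The two basis curves of the $j$-th cusp have logarithmic holonomies $u_j$ and $v_j=v_j(u)$, and I will set $x_j=(u_j,v_j)$. I will use the following facts, due to Thurston \cite{thurston} and to Neumann and Zagier \cite[Theorems 2 and 3, and Section 4]{nz}; see \cite{pp} for the treatment of flat tetrahedra. For disconnected $N$ they follow by taking products.
\begin{enumerate}[(a)]
\item We have $v_j=u_j\tau_j(u)$, where $\tau_j$ is holomorphic and $\im\tau_j(0)>0$. There is a holomorphic function $\Phi$ with $\Phi(0)=0$ and $\partial\Phi/\partial u_j=2v_j$. In particular the matrix $Z=(\partial v_j/\partial u_l)$ is symmetric.
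\item Each $e^{v_j}$ is an algebraic function of $e^{u_1},\dots,e^{u_k}$. (All of these are rational functions on a $k$-dimensional variety, defined by the gluing equations.)
\item Let $s$ be a filling coefficient. Suppose that $u\in U$ satisfies
\begin{equation}\label{filling equations}
\langle s_j,x_j\rangle=2\pi i\ \text{ if }s_j\ne\infty,\qquad u_j=0\ \text{ if }s_j=\infty.
\end{equation}
Then $N(s)$ is hyperbolic. If $s_j\ne\infty$, the core of the $j$-th solid torus is a closed geodesic of length $|u_j|^2\im\tau_j(u)/2\pi$. The volume of $N(s)$ is
$$F(u):=\vol N+\frac14\im\Big(\Phi(u)+\sum_ju_j\bar v_j-\sum_ju_jv_j\Big).$$
\end{enumerate}
Differentiating the last formula gives
\begin{equation}\label{dvol}
dF=-\frac12\sum_j\omega(\re x_j,\,d\im x_j).
\end{equation}
\end{para}

\begin{para}\label{complexify}
It will be necessary to treat $u$ and $\bar u$ as independent variables. For $a=(u,u')\in U\times U$, set $v'_j=\overline{v_j(\overline{u'})}$ and $x'_j=(u'_j,v'_j)$, and define
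$$\xi=\xi(a)=(x_1,\dots,x_k,x'_1,\dots,x'_k)\in\CC^{4k}.$$
The formula for $F$ shows that there is a holomorphic function $\widehat F$ on $U\times U$ with $\widehat F(u,\bar u)=F(u)$. By (\ref{dvol}) it satisfies
\begin{equation}\label{complex dvol}
d\widehat F=\frac i8\sum_j\omega(x_j+x'_j,\,dx_j-dx'_j).
\end{equation}

By a {\it differential algebra} on a polydisc I will mean a finitely generated $\QQ$-algebra of functions, holomorphic on a neighborhood of the closed polydisc, which contains the coordinate functions and is closed under partial differentiation.
\end{para}

\begin{lemma}\label{ring}
After $U$ is shrunk, there is a differential algebra $\calb$ on $U\times U$ such that:
\begin{enumerate}
\item $\calb$ contains $\widehat F$, the constants $i$ and $\pi$, the coordinates of $\xi$, and the exponentials of the coordinates of $\pm\xi$; and
\item if $\delta$ is a derivation from $\calb$ to a $\calb$-module which kills the constant functions in $\calb$, then
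$$e^{-v_j}\delta(e^{v_j})=\sum_l\frac{\partial v_j}{\partial u_l}\,e^{-u_l}\delta(e^{u_l})$$
for each $j$, and the same holds with $u'$ and $v'$ in place of $u$ and $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
I will use Artin and Mazur's description of algebraic functions \cite{am}. By \ref{nz facts}(b), the $e^{\pm u_j}$ and $e^{\pm v_j}$ generate a $\CC$-algebra of dimension $k$ inside the ring of holomorphic germs at $0\in\CC^k$. The ring of germs is an integrally closed domain, so it contains the normalization of this algebra. The normalization is the coordinate ring of a normal affine variety of dimension $k$, and we obtain a germ of holomorphic map from $(\CC^k,0)$ to this variety. The logarithms of the functions $e^{u_j}$ provide a left inverse, so the image is a smooth analytic germ of dimension $k$. Since a normal variety is analytically irreducible at every point, the map is a local isomorphism.

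After inverting a function that does not vanish at $0$, we therefore have an algebra of germs $\cala=\CC[f_1,\dots,f_r]$, with the $e^{\pm u_j}$ and $e^{\pm v_j}$ among its generators, whose module of differentials $\Omega_{\cala/\CC}$ is free on the $d(e^{u_l})$. It follows that for $f\in\cala$ we have $\partial f/\partial u_l\in\cala$ and
$$df=\sum_l\frac{\partial f}{\partial u_l}\,e^{-u_l}\,d(e^{u_l})\quad\text{in }\Omega_{\cala/\CC}.$$
Modules of differentials commute with direct limits. Hence there is a finitely generated $\QQ$-algebra $E_0\subset\CC$ such that $\cala_0=E_0[f_1,\dots,f_r]$ is closed under partial differentiation, and such that the displayed identity holds in $\Omega_{\cala_0/E_0}$ for $f=f_1,\dots,f_r$.

Let $\calb$ be generated by $\cala_0$, by the functions $\overline{f(\overline{u'})}$ for $f\in\cala_0$, and by the functions listed in (1). It is closed under differentiation because of (\ref{complex dvol}) and because $\partial v_j/\partial u_l=e^{-v_j}\,\partial e^{v_j}/\partial u_l\in\cala_0$. Assertion (2) follows from the displayed identity for $f=e^{v_j}$, and from its conjugate.
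\end{proof}

\begin{para}\label{fix U}
Fix $U$ and $\calb$ as in Lemma \ref{ring}. Since $Z(0)$ is diagonal with entries $\tau_j(0)$, we may assume that the $\im\tau_j$ and the eigenvalues of $\im Z$ are bounded below by a positive constant on $\overline U$.

Let $\cals(L)$ denote the set of $k$-tuples $s$ in which each entry is either $\infty$ or a vector in $\RR^2$ of norm at least $L$.
\end{para}

\begin{lemma}\label{estimates}
There are constants $L_0$ and $C$ such that for each $s\in\cals(L_0)$, the equations {\rm(\ref{filling equations})} have a unique solution $u(s)\in U$, and:
\begin{enumerate}
\item $|u_j(s)|\asymp|s_j|^{-1}$ whenever $s_j\ne\infty$; and
\item if $\tilde s$ is obtained from $s$ by changing some finite entries to $\infty$, and $\rho$ is the least norm of a changed entry, then
$$|u(s)-u(\tilde s)|\le C\rho^{-1}\qquad\text{and}\qquad F(u(\tilde s))-F(u(s))\asymp\rho^{-2}.$$
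\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Theta_s:\overline U\to\CC^k$ have $j$-th component $2\pi i/(p_j+q_j\tau_j(u))$ if $s_j=(p_j,q_j)$, and $0$ if $s_j=\infty$. The solutions of (\ref{filling equations}) are the fixed points of $\Theta_s$. We have $|p_j+q_j\tau_j(u)|\asymp|s_j|$, so the $j$-th component and its first derivatives are $O(|s_j|^{-1})$. For large $L_0$ it follows that $\Theta_s$ maps $\overline U$ into $U$ with Lipschitz constant at most $1/2$. This gives existence, uniqueness and (1). As $\Theta_s-\Theta_{\tilde s}=O(\rho^{-1})$, it also gives the first part of (2).

For the second part, let $s(t)$, for $t\ge1$, be obtained from $s$ by multiplying the entries to be changed by $t$. Then $u(s(t))$ is smooth in $t$, and tends to $u(\tilde s)$ as $t\to\infty$. If $s_j=\infty$ then $x_j=0$ along this path. Otherwise $\langle s_j(t),\re x_j\rangle=0$ and $\langle s_j(t),\im x_j\rangle=2\pi$. So $\re x_j=\ell_js_j(t)^\perp$, where
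$$2\pi\ell_j=\omega(\re x_j,\im x_j)=|u_j|^2\im\tau_j\asymp|s_j(t)|^{-2}.$$
Furthermore,
$$\omega\Big(\re x_j,\frac d{dt}\im x_j\Big)=\ell_j\Big\langle s_j(t),\frac d{dt}\im x_j\Big\rangle=-\ell_j\Big\langle\frac d{dt}s_j(t),\im x_j\Big\rangle.$$
This is $-2\pi\ell_j/t$ for the changed entries and $0$ for the others. By (\ref{dvol}) we get $dF/dt\asymp\rho^{-2}t^{-3}$, and it remains to integrate from $1$ to $\infty$.
\end{proof}

\section{The asymptotic field}\label{field section}

This section recalls a construction of Robinson's \cite{lr}.

\begin{para}\label{the field}
Fix a non-principal ultrafilter $\calu$ on the positive integers; ``almost all $n$'' will refer to $\calu$. Fix real numbers $R_n\ge2$ tending to infinity. A sequence $(y_n)$ of complex numbers, defined for almost all $n$, is {\it moderate} if for some $C$ we have $|y_n|\le R_n^C$ for almost all $n$. It is {\it negligible} if for every $C$ we have $|y_n|\le R_n^{-C}$ for almost all $n$. Let $\FF$ be the ring of moderate sequences modulo negligible ones. A moderate sequence which is not negligible has a moderate reciprocal, so $\FF$ is a field. It contains $\CC$, and complex conjugation acts on it termwise. The formula
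$$\nu(y)=-\lim_\calu\frac{\log|y_n|}{\log R_n}$$
defines a non-archimedean valuation $\nu:\FF\to\RR\cup\{\infty\}$, which is trivial on $\CC$. The class $R$ of $(R_n)$ has $\nu(R)=-1$. The valuation of a tuple is the least valuation of an entry. I will write $\frakm(d)=\{y\in\FF:\nu(y)\ge d\}$.

An {\it integer element} of $\FF$ is the class of a moderate sequence of rational integers. The only arithmetic input to the proof of Theorem B is the observation that {\it an integer element lying in $\frakm(1)$ is zero}.
\end{para}

\begin{lemma}
The valued field $\FF$ is complete.
\end{lemma}

\begin{proof}
It suffices to find a limit for a sequence $y^1,y^2,\dots$ in $\FF$ such that $\nu(y^{e+1}-y^e)>e$ for all $e$. Choose representatives. Let $r(n)$ be the largest $r\le n$ such that $|y_n^{e+1}-y_n^e|\le R_n^{-e}$ for all $e<r$, and set $y_n=y_n^{r(n)}$. For each $r$ and almost all $n$ we have $r(n)\ge r$, and hence $|y_n-y_n^r|\le2R_n^{-r}$. So $(y_n)$ defines an element $y\in\FF$ with $\nu(y-y^r)\ge r$ for all $r$.
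\end{proof}

\section{Runge's method}\label{runge section}

The purpose of this section is to prove Corollary \ref{runge}. It says that integer elements which are determined by suitable analytic equations from a few parameters generate a field of small transcendence degree.

\begin{definitions}
For a finite set $X\subset\FF$, let $P_X(d)$ denote the $\QQ$-span of the products of at most $d$ elements of $X$, with repetitions allowed and the empty product included. By the theory of the Hilbert polynomial, $\dim_\QQ P_X(d)=O(d^r)$, where $r=\trdeg_\QQ\QQ(X)$.

An element $y\in\FF$ will be called {\it $X$-tame} if there is a constant $C$ such that $y\in P_X(Cd)+\frakm(d)$ for every integer $d\ge1$.
\end{definitions}

\begin{lemma}\label{count}
If $\trdeg_\QQ\QQ(X)=r$, then any $r+1$ integer elements of $\FF$ which are $X$-tame are algebraically dependent over $\QQ$.
\end{lemma}

\begin{proof}
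By taking differences of successive approximations, we may write each of the given elements as a convergent series $\sum_{e\ge0}b_e$, where
$$b_e\in P_X(C(e+1))\quad\text{and}\quad\nu(b_e)\ge e-C$$
for a single positive integer $C$. A monomial of degree $d'\le d$ in the given elements is then a convergent sum of products of $d'$ such terms. A product whose indices add up to $e$ lies in $P_X(C(e+d))$ and has valuation at least $e-Cd$. It therefore lies in $\frakm(1)$ if $e>Cd$, and in $P_X(C(C+1)d)$ otherwise.

Thus, modulo $\frakm(1)$, the monomials of degree at most $d$ span a $\QQ$-vector space of dimension $O(d^r)$. There are at least $d^{r+1}/(r+1)!$ such monomials. For large $d$, some non-trivial integer combination of them lies in $\frakm(1)$. Being an integer element, it is zero.
\end{proof}

\begin{definitions}\label{admissible}
Let $h=(h_1,\dots,h_w)$ be indeterminates. Let $\calt$ denote the ring of power series $G=\sum g_\alpha h^\alpha$ over $\FF$ such that $\nu(g_\alpha)+|\alpha|\to\infty$ as $|\alpha|\to\infty$, and set
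$$\nu_1(G)=\min_\alpha\,(\nu(g_\alpha)+|\alpha|).$$
We have $\nu_1(GH)\ge\nu_1(G)+\nu_1(H)$, and $\calt$ is complete with respect to $\nu_1$.

Let $Y\subset\FF$ be finite, and let $z\in\FF^w$. A series $G\in\calt$ will be called {\it $(Y,z)$-admissible} if there is a constant $C$ with the following property: for each integer $d\ge1$ there is a polynomial $G_d$ in $w$ variables, of degree at most $Cd$ and with coefficients in $P_Y(Cd)$, such that
$$\nu_1\big(G(h)-G_d(z+h)\big)\ge d.$$
The admissible series form a $\QQ$-algebra, which contains $Y$ and the coordinates of $z+h$. (For a product $GH$, use the polynomials $G_{d+c}H_{d+c}$, where $c\ge0$ is an integer such that $\nu_1(G)\ge-c$ and $\nu_1(H)\ge-c$.)
\end{definitions}

\begin{proposition}\label{implicit}
Let $G$ be a $w$-tuple of $(Y,z)$-admissible series. Suppose that $G(0)=0$, and that the Jacobian matrix $J$ of $G$ at $0$ is invertible. Then there is a finite set $X\subset\FF$, algebraic over $\QQ(Y,R)$, such that every coordinate of $z$ is $X$-tame.
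\end{proposition}

\begin{proof}
For a tuple $\Psi$ of power series in $\eta=(\eta_1,\dots,\eta_w)$ whose coefficients tend to $0$, let $\nu_0(\Psi)$ denote the least valuation of a coefficient. If $\Psi$ has $w$ components and $\nu_0(\Psi-\eta)\ge1$, then $\eta\mapsto\eta-\Psi(\eta)$ is a contraction of $\frakm(0)^w$ into $\frakm(1)^w$. In this case $\Psi$ has exactly one zero in $\frakm(0)^w$, and this zero lies in $\frakm(1)^w$.

The first step is to find an algebraic point near $z$. Let $G_d$ be tuples of polynomials as in \ref{admissible}. Let $K$ be a positive integer, and set $\varepsilon=R^{-K}$ and
$$\Psi(\eta)=\varepsilon^{-1}J^{-1}G(\varepsilon\eta),\qquad\Psi_d(\eta)=\varepsilon^{-1}J^{-1}G_d(z+\varepsilon\eta).$$
The coefficient of $\eta^\alpha$ in $\varepsilon^{-1}G(\varepsilon\eta)$ has valuation at least $\nu_1(G)-1+(K-1)(|\alpha|-1)$. Since $\Psi-\eta$ has only terms of degree at least $2$, we may fix $K$ so large that $\nu_0(\Psi-\eta)\ge1$. Thus $0$ is the only zero of $\Psi$ in $\frakm(0)^w$.

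There is an integer $c\ge0$ such that $\nu_0(\Psi-\Psi_d)\ge d-c$ for all $d$. Set $d_0=c+2$. Then $\nu_0(\Psi_{d_0}-\eta)\ge1$, so $\Psi_{d_0}$ has a zero $\eta^0\in\frakm(1)^w$. Its Jacobian matrix $B$ at $\eta^0$ is congruent to the identity modulo $\frakm(1)$. Hence
$$z^0:=z+\varepsilon\eta^0$$
is a zero of $G_{d_0}$ at which the Jacobian matrix $J_0=JB$ is invertible. As $G_{d_0}$ has coefficients in $\QQ(Y)$, the coordinates of $z^0$ are algebraic over $\QQ(Y)$. Let $X$ consist of $Y$, the elements $\varepsilon^{\pm1}$, the coordinates of $z^0$ and the entries of $J_0^{-1}$. Then $X$ is algebraic over $\QQ(Y,R)$.

The second step is to expand $z$ about $z^0$. Set $\Lambda_0(\eta)=\eta$, and for $e\ge1$ set
$$\Lambda_e(\eta)=\varepsilon^{-1}J_0^{-1}G_{d_0+e-1}(z^0+\varepsilon\eta)=B^{-1}\Psi_{d_0+e-1}(\eta^0+\eta)$$
and $b_e=\Lambda_{e-1}-\Lambda_e$. The first expression for $\Lambda_e$ shows that the polynomials $b_e$ have coefficients in $P_X(C'e)$, for a constant $C'$. The second shows that $\nu_0(b_1)\ge1$, and that $\nu_0(b_e)\ge d_0+e-2-c=e$ for $e\ge2$. So the coefficients of $b_e$ lie in the $\QQ$-vector space
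$$W_e:=P_X(C'e)\cap\frakm(e).$$
Note that $W_eW_{e'}\subset W_{e+e'}$. For $\eta\in\frakm(0)^w$ we have $\sum_{e\ge1}b_e(\eta)=\eta-B^{-1}\Psi(\eta^0+\eta)$. Hence $-\eta^0$ is the only solution in $\frakm(0)^w$ of
\begin{equation}\label{fixed point}
\eta=\sum_{e\ge1}b_e(\eta).
\end{equation}

Now let $t$ be an indeterminate. The equation $\eta(t)=\sum_{e\ge1}t^eb_e(\eta(t))$ determines, recursively, a formal power series $\eta(t)=\sum_{e\ge1}\gamma_et^e$ with $\gamma_e\in\FF^w$. Each coordinate of $\gamma_e$ is a finite sum of products, each consisting of a coefficient of some $b_{e_0}$ and coordinates of some $\gamma_{e_1},\dots,\gamma_{e_l}$, where $e_0\ge1$, $l\ge0$ and $e_0+\dots+e_l=e$. By induction, the coordinates of $\gamma_e$ lie in $W_e$.

The power series whose $e$-th coefficient lies in $\frakm(e)$ for every $e$ form a ring. Setting $t=1$ is a homomorphism from this ring to $\FF$, and it is continuous for the $t$-adic topology. Hence $\sum\gamma_e$ solves (\ref{fixed point}), and so equals $-\eta^0$. We conclude that $z=z^0+\varepsilon\sum\gamma_e$. Truncating this series shows that the coordinates of $z$ are $X$-tame.
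\end{proof}

Combining Proposition \ref{implicit} with Lemma \ref{count} gives:

\begin{corollary}\label{runge}
Under the hypotheses of Proposition \ref{implicit}, those coordinates of $z$ that are integer elements generate a field of transcendence degree at most $|Y|+1$ over $\QQ$.\qed
\end{corollary}

\section{Integer points and derivations}\label{derivation section}

\begin{definitions}
Let $\calb$ be a differential algebra on a polydisc, in the sense of \ref{complexify}. An {\it $\FF$-point} of the polydisc is a tuple $a$ of elements of $\FF$ represented by a sequence $(a_n)$ of points of the polydisc. For $\phi\in\calb$, let $\phi(a)\in\FF$ denote the class of $(\phi(a_n))$. This is well defined because $\phi$ is bounded and Lipschitz, and $\phi\mapsto\phi(a)$ is a ring homomorphism from $\calb$ to $\frakm(0)$.

A derivation $\partial:\FF\to\FF$ will be said to {\it obey the chain rule at $a$} if
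$$\partial(\phi(a))=(\nabla\phi)(a)\cdot\partial a\qquad\text{for every }\phi\in\calb.$$
Here and below, derivations are applied to tuples coordinate by coordinate. The kernel of $\partial$ is its {\it field of constants}; it is algebraically closed in $\FF$. Recall also that in characteristic $0$, every derivation from a subring of $\FF$ to $\FF$ extends to a derivation of $\FF$.
\end{definitions}

\begin{proposition}\label{derivations}
Let $\calb$ be a differential algebra on a polydisc, let $a^0$ be an $\FF$-point, and let $Y_0\subset\FF$ be finite. Let $\Sigma$ be an uncountable set of tuples of integer elements of $\FF$, all of the same length. Suppose that for each $s\in\Sigma$ we are given an $\FF$-point $a(s)$ with $\nu(a(s)-a^0)\ge1$. Then there exist $s\in\Sigma$ and a derivation $\partial$ of $\FF$, with field of constants $E$, such that:
\begin{enumerate}
\item $Y_0\subset E$;
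\item $\partial$ obeys the chain rule at $a(s)$;
\item $\trdeg_EE(s)\le1$; and
\item $\partial s$ and $\partial(a(s))$ are not both zero.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a finite generating set of $\calb$ which includes the coordinate functions, and enlarge $Y_0$ to contain the values of the generators at $a^0$. Set $g=|Y_0|+2$.

Only countably many tuples are algebraic over a given finitely generated field. So we may choose $s^1,\dots,s^g\in\Sigma$ in such a way that each of the extensions
$$\QQ(s^1,\dots,s^{l-1})\subset\QQ(s^1,\dots,s^l)$$
is transcendental. Choose a transcendence basis for the $l$-th extension from among the coordinates of $s^l$, and let $Y_l$ be obtained from this basis by deleting one element. Set $Y=Y_0\cup\dots\cup Y_g$ and $r=\trdeg_\QQ\QQ(s^1,\dots,s^g)$. Then
\begin{equation}\label{too few}
|Y|\le|Y_0|+r-g=r-2.
\end{equation}
Write $a^l=a(s^l)$ and $z=(s^1,a^1,\dots,s^g,a^g)\in\FF^w$. Let $h^l$ denote the block of the indeterminates $h_1,\dots,h_w$ that corresponds to $a^l$.

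For $\phi\in\calb$ and $1\le l\le g$, consider the Taylor series
$$\phi_l(h)=\sum_\alpha\frac{\phi^{(\alpha)}(a^0)}{\alpha!}\,(a^l-a^0+h^l)^\alpha.$$
The term with index $\alpha$ has $\nu_1\ge|\alpha|$, so the series converges in $\calt$. I claim that $\phi_l$ is $(Y,z)$-admissible. Indeed, each partial derivative of a generator of $\calb$ is a rational polynomial in the generators. By the Leibniz rule, $\phi^{(\alpha)}$ is then a rational polynomial of degree $O(|\alpha|+1)$ in the generators. So the Taylor polynomial of $\phi$ at $a^0$ of degree $d-1$ has coefficients in $P_Y(Cd)$, for a constant $C$, and these polynomials provide the required approximations.

The derivatives of $\phi$ of any given order are bounded on the polydisc. By Taylor's theorem, the value and the gradient at $a^l$ of the Taylor polynomial of degree $d-1$ therefore agree with those of $\phi$ modulo $\frakm(d-1)$. Letting $d\to\infty$, we find that
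\begin{equation}\label{first order}
\phi_l(h)=\phi(a^l)+(\nabla\phi)(a^l)\cdot h^l+(\text{terms of higher degree in }h).
\end{equation}

Now consider all the $(Y,z)$-admissible series $G$ such that $G(0)=0$. If their gradients at $0$ spanned $\FF^w$, we could apply Corollary \ref{runge} to $w$ of them. This would give $r\le|Y|+1$, contrary to (\ref{too few}). Hence there is a non-zero vector $\dot z\in\FF^w$ such that $\nabla G(0)\cdot\dot z=0$ for all these series. It follows that the rule
$$G(0)\longmapsto\nabla G(0)\cdot\dot z,$$
where $G$ now ranges over all admissible series, is a well-defined derivation from a subring of $\FF$ to $\FF$. Extend it to a derivation $\partial$ of $\FF$. Then $\partial$ kills $Y$, and $\partial z=\dot z$. By (\ref{first order}), $\partial$ obeys the chain rule at each $a^l$.

Let $l$ be the least index such that $\partial s^l$ and $\partial a^l$ are not both zero, and take $s=s^l$. Then (1), (2) and (4) hold. The field $E$ contains $Y_l$ and the coordinates of $s^1,\dots,s^{l-1}$, which gives (3).
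\end{proof}

\section{Volume and differential algebra}\label{ax section}

This section shows, in the language of derivations, that the volume cannot be constant along an algebraic curve of real filling coefficients. I will use the following theorem.

\begin{theorem}[{Ax \cite[Theorem 3]{ax}}]\label{ax}
Let $\partial$ be a derivation of a field of characteristic $0$, with field of constants $E$. Let $\xi_1,\dots,\xi_r$ and $y_1,\dots,y_r$ be non-zero elements, where $r\ge1$, such that $\partial y_l=y_l\,\partial\xi_l$ for each $l$. If the $\xi_l$ are $\QQ$-linearly independent modulo $E$, then
$$\trdeg_EE(\xi_1,\dots,\xi_r,y_1,\dots,y_r)\ge r+1.$$
\end{theorem}

\begin{para}\label{setting}
Let $N$, $U$ and $\calb$ be as in \ref{fix U}. Let $a=(u,\bar u)$ be an $\FF$-point of $U\times U$. In this section $x_j$, $x_j'$, $\xi$ and $Z$ denote the values of these functions at $a$, and $y$ denotes the value at $a$ of the tuple of exponentials of the coordinates of $\xi$. Thus $\xi\in\FF^{4k}$ and $y\in(\FF^\times)^{4k}$.

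Suppose that for each $j$ we are given a non-zero vector $s_j\in\FF^2$ which is fixed by conjugation, and a number $c_j\in\{0,2\pi i\}$, such that
\begin{equation}\label{linear equations}
\langle s_j,x_j\rangle=c_j\qquad\text{and}\qquad\langle s_j,x'_j\rangle=-c_j.
\end{equation}
Set $s=(s_1,\dots,s_k)$.

Write a vector of $\FF^{4k}$ as $\zeta=(\zeta_1,\dots,\zeta_k,\zeta'_1,\dots,\zeta'_k)$, where $\zeta_j=(\dot u_j,\dot v_j)$ and $\zeta'_j=(\dot u'_j,\dot v'_j)$. Define an alternating form and two subspaces by
\begin{gather*}
\Omega(\zeta,\chi)=\sum_j\big(\omega(\zeta_j,\chi_j)-\omega(\zeta'_j,\chi'_j)\big),\\
H=\{\zeta:\dot v=Z\dot u,\ \dot v'=\overline Z\dot u'\},\qquad
\call=\{\zeta:\langle s_j,\zeta_j\rangle=\langle s_j,\zeta'_j\rangle=0\text{ for all }j\}.
\end{gather*}
\end{para}

\begin{lemma}\label{positivity}
The subspaces $H$ and $\call$ are isotropic for $\Omega$. If $0\ne\zeta\in H$ then $\Omega(\bar\zeta,\zeta)\ne0$. Furthermore, $H\cap\call=\{0\}$.
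\end{lemma}

\begin{proof}
The space $H$ is isotropic because $Z$ is symmetric. The space $\call$ is isotropic because the components $\zeta_j$ and $\zeta_j'$ of its vectors are multiples of $s_j^\perp$. For $\zeta\in H$ we compute
$$\Omega(\bar\zeta,\zeta)=2i\Big(\overline{\dot u}\cdot(\im Z)\dot u+\overline{\dot u'}\cdot(\im Z)\dot u'\Big).$$
By \ref{fix U}, $\im Z$ is represented by uniformly positive definite matrices. So if the right-hand side is negligible, then so are $\dot u$ and $\dot u'$, and $\zeta=0$. The last assertion follows, since $\call$ is isotropic and is invariant under conjugation.
\end{proof}

\begin{proposition}\label{no curves}
In the setting of \ref{setting}, let $\partial$ be a derivation of $\FF$ which obeys the chain rule at $a$, and let $E$ be its field of constants. Suppose that $\widehat F(a)\in E$ and that $\trdeg_EE(s)\le1$. Then $\partial\xi=0$.
\end{proposition}

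\begin{proof}
The chain rule shows that $E$ contains the constants in $\calb$, and in particular the $c_j$. It also shows that $\partial y/y=\partial\xi\in H$, where the quotient is taken coordinate by coordinate. Assume that $\partial\xi\ne0$.

If $\partial s=0$, then (\ref{linear equations}) gives $\partial\xi\in H\cap\call$, which contradicts Lemma \ref{positivity}. So some coordinate $\sigma$ of $s$ has $\partial\sigma\ne0$. Dividing $\partial$ by $\partial\sigma$ does not affect the hypotheses, so we may assume that $\partial\sigma=1$. Since $\sigma$ is transcendental over $E$, the field $E(s)$ is algebraic over $E(\sigma)$. It follows that $\partial$ maps $E(s)$ into itself.

Let $W$ be the smallest subspace of $\FF^{4k}$ that is defined over $\QQ$ and contains $\partial\xi$, and set $r=\dim W\ge1$. An integer vector $b$ is orthogonal to $W$, for the standard dot product, if and only if $b\cdot\xi\in E$. In that case the monomial $y^b$ lies in $E$ as well. In particular, some $r$ of the coordinates of $\xi$ are $\QQ$-linearly independent modulo $E$. By Theorem \ref{ax}, the field $K=E(s,\xi,y)$ has transcendence degree at least $r+1$ over $E$, and hence at least $r$ over $E(s)$. Thus the $\FF$-vector space $\cald$ of derivations $K\to\FF$ that kill $E(s)$ has dimension at least $r$.

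Let $\delta\in\cald$. As $\delta$ kills $b\cdot\xi$ and $y^b$ for every integer vector $b$ orthogonal to $W$, both $\delta\xi$ and $\delta y/y$ lie in $W$. By (\ref{linear equations}) we have $\delta\xi\in\call$. If we extend $\delta$ to $\FF$ and apply Lemma \ref{ring}(2) to the derivation $\phi\mapsto\delta(\phi(a))$, we find that $\delta y/y\in H$. Since $H\cap\call=\{0\}$, and since $\delta$ is determined by $\delta\xi$ and $\delta y$, the linear map
\begin{equation}\label{onto}
\cald\longrightarrow W,\qquad\delta\longmapsto\delta\xi+\delta y/y
\end{equation}
is injective. By comparison of dimensions it is surjective.

I claim that
\begin{equation}\label{orthogonal}
\Omega(\delta\xi,\partial\xi)=0\quad\text{for every }\delta\in\cald.
\end{equation}
By (\ref{linear equations}) we may write $x_j+x'_j=\mu_js_j^\perp$ with $\mu_j\in K$, and we have
\begin{equation}\label{swap}
\langle\partial s_j,x_j\rangle=-\omega(s_j^\perp,\partial x_j),\qquad\langle\partial s_j,x'_j\rangle=-\omega(s_j^\perp,\partial x'_j).
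\end{equation}
Since $\partial(\widehat F(a))=0$, the chain rule and (\ref{complex dvol}) give $\sum_j\mu_j\,\omega(s_j^\perp,\partial x_j-\partial x'_j)=0$. By (\ref{swap}) this says that
\begin{equation}\label{algebraic relation}
\sum_j\mu_j\,\langle\partial s_j,\,x_j-x'_j\rangle=0.
\end{equation}
This is a relation in $K$, and $\delta$ kills $s_j$ and $\partial s_j$, whose coordinates lie in $E(s)$. Write $\delta x_j=\alpha_js_j^\perp$ and $\delta x'_j=\alpha'_js_j^\perp$, so that $\delta\mu_j=\alpha_j+\alpha'_j$. Applying $\delta$ to (\ref{algebraic relation}), and using $\mu_js_j^\perp=x_j+x_j'$, we obtain
\begin{align*}
0&=\sum_j\Big((\alpha_j+\alpha'_j)\langle\partial s_j,x_j-x'_j\rangle+(\alpha_j-\alpha'_j)\langle\partial s_j,x_j+x'_j\rangle\Big)\\
&=2\sum_j\Big(\alpha_j\langle\partial s_j,x_j\rangle-\alpha'_j\langle\partial s_j,x'_j\rangle\Big).
\end{align*}
By (\ref{swap}) the last expression is $-2\,\Omega(\delta\xi,\partial\xi)$, and (\ref{orthogonal}) is proved.

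We also have $\Omega(\delta y/y,\partial\xi)=0$, because $H$ is isotropic. Since (\ref{onto}) is surjective, it follows that $\Omega(\zeta,\partial\xi)=0$ for every $\zeta\in W$. But $W$ is defined over $\QQ$, so it contains $\overline{\partial\xi}$. Thus $\Omega(\overline{\partial\xi},\partial\xi)=0$, which contradicts Lemma \ref{positivity}.
\end{proof}

\section{Dehn fillings and volumes}\label{filling section}

In view of \ref{nz facts}(c), the following result contains Theorem B of the Introduction. The entries of $s$ need not be primitive vectors here.

\begin{theorem}\label{fillings}
Let $N$ be a hyperbolic $3$-manifold with $k\ge1$ cusps. There are constants $L\ge L_0$, $A$ and $m$ with the following property. Let $T\ge L$, and consider the tuples $s\in\cals(L)$ whose finite entries lie in $\ZZ^2$ and have norm at most $T$. Then any interval of length $T^{-A}$ contains $F(u(s))$ for at most $m$ of these tuples.
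\end{theorem}

\begin{proof}
Assume the contrary. Then for every large integer $n$ there exist $T_n\ge n$ and a finite set $S_n\subset\cals(n)$, with $|S_n|\to\infty$, such that the finite entries of the elements of $S_n$ are integer vectors of norm at most $T_n$, and
\begin{equation}\label{cluster}
|F(u(s))-F(u(s'))|\le T_n^{-n}\quad\text{for all }s,s'\in S_n.
\end{equation}
These properties persist if we pass to a subsequence and renumber it.

The first task is to choose the scale $R_n$. A function on a set with at least $l^2$ elements is constant or injective on some subset with $l$ elements. Applying this to the $k$ entries in turn, we may shrink the $S_n$, keeping $|S_n|\to\infty$, so that each entry is either constant or injective on $S_n$. After passing to a subsequence, the set $I\subset\{1,\dots,k\}$ of indices of the injective entries is non-empty and independent of $n$. After discarding at most $k$ elements of $S_n$, we may assume that the entries indexed by $I$ are always finite. Define
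$$\rho(s)=\min_{j\in I}|s_j|\qquad\text{and}\qquad R_n=\min_{s\in S_n}\rho(s).$$
Then $n\le R_n\le T_n$. Let $\FF$ be the field of \ref{the field} defined by the sequence $(R_n)$.

Changing the entries indexed by $I$ to $\infty$ turns all the elements of $S_n$ into a single tuple $s^0_n$. For $s\in S_n$, Lemma \ref{estimates} gives
\begin{equation}\label{near}
|u(s)-u(s_n^0)|\le CR_n^{-1}
\end{equation}
and $F(u(s^0_n))-F(u(s))\asymp\rho(s)^{-2}$. By (\ref{cluster}), the latter difference varies by at most $R_n^{-n}$ as $s$ ranges over $S_n$. Since $\rho(s)=R_n$ for some $s\in S_n$, it follows that for large $n$ we have
\begin{equation}\label{same scale}
\rho(s)\asymp R_n\quad\text{for all }s\in S_n.
\end{equation}

Next I will produce uncountably many tuples of integer elements of $\FF$. Enumerate each $S_n$, and for $\theta\in(0,1)$ let $s_n^\theta$ denote its $\lceil\theta|S_n|\rceil$-th element. If $\theta\ne\theta'$, then for large $n$ the tuples $s_n^\theta$ and $s_n^{\theta'}$ differ in every entry indexed by $I$. Let $J(\theta)$ denote the set of indices $j$ for which the $j$-th entries of the $s_n^\theta$ are finite for almost all $n$ and form a moderate sequence. By (\ref{same scale}), $J(\theta)$ meets $I$. Fix a set $J$ which is equal to $J(\theta)$ for uncountably many $\theta$, and consider only these values of $\theta$ from now on.

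Define $s(\theta)\in(\FF^2)^k$ as follows. For $j\in J$, its $j$-th entry is the class of the sequence of $j$-th entries of the $s_n^\theta$; for $j\notin J$, its $j$-th entry is $(1,0)$. The $s(\theta)$ are tuples of integer elements, and they are distinct because $J$ meets $I$. Let $\Sigma$ denote the uncountable set that they form.

Let $\tilde s_n^\theta$ be obtained from $s_n^\theta$ by changing the entries not indexed by $J$ to $\infty$. Let $a(\theta)$ and $a^0$ be the $\FF$-points $(u,\bar u)$ of $U\times U$ defined by the sequences $u(\tilde s_n^\theta)$ and $u(s_n^0)$ respectively. The reciprocals of the norms of the changed entries are negligible. So by Lemma \ref{estimates}, the passage from $s_n^\theta$ to $\tilde s_n^\theta$ alters $u$ and $F(u)$ by negligible amounts. It now follows from (\ref{near}) that $\nu(a(\theta)-a^0)\ge1$, and from (\ref{cluster}) that
$$t:=\widehat F(a(\theta))\in\FF$$
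is independent of $\theta$. Furthermore, by (\ref{filling equations}), the equations (\ref{linear equations}) hold for $s(\theta)$ and $a(\theta)$, with $c_j=2\pi i$ for $j\in J$ and $c_j=0$ for $j\notin J$.

Apply Proposition \ref{derivations} with $Y_0=\{t\}$. It gives a derivation $\partial$ and a value of $\theta$ such that, with $s=s(\theta)$ and $a=a(\theta)$, the hypotheses of Proposition \ref{no curves} hold, while $\partial s$ and $\partial a$ are not both zero. By Proposition \ref{no curves} we have $\partial\xi=0$, and in particular $\partial a=0$.

For $j\notin J$ we obviously have $\partial s_j=0$. For $j\in J$, differentiating (\ref{linear equations}) gives $\langle\partial s_j,x_j\rangle=\langle\partial s_j,x'_j\rangle=0$. The determinant $\omega(x_j,x_j')$ is represented by numbers of absolute value $2|u_j|^2\im\tau_j$. By Lemma \ref{estimates}(1) and the definition of $J$, these are not negligible. So $x_j$ and $x_j'$ form a basis of $\FF^2$, and $\partial s_j=0$. Thus $\partial s$ and $\partial a$ are both zero, a contradiction.
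\end{proof}

\section{Multiplicities, trace fields and Margulis numbers}\label{final section}

This section contains the proofs of Theorems C and A of the Introduction. Two further known results will be needed.

\begin{para}\label{jt}
The first is the theorem of J\o rgensen and Thurston (\cite[Chapter 5]{thurston}; see also \cite{gromov} and \cite[Chapter E]{bp}). Every sequence of hyperbolic $3$-manifolds of bounded volume has a subsequence which is either constant, or has the form $N(s^n)$ for a fixed cusped manifold $N$ and filling coefficients $s^n$ with $\min_j|s^n_j|\to\infty$. For disconnected manifolds this follows by treating one component at a time.
\end{para}

\begin{para}\label{jeon}
The second is needed only for statements about trace fields. It is Jeon's bounded height theorem \cite[Theorems 1.4 and 3.1]{jeonheight}. For every connected cusped hyperbolic $3$-manifold $N$ there are constants $L$ and $C$ such that, for every filling coefficient $s\in\cals(L)$, the values of $e^{u_j}$ and $e^{v_j}$ at $u(s)$ are algebraic numbers of absolute logarithmic height at most $C$.
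\end{para}

\begin{lemma}\label{cover}
Suppose that a number $L(N)\ge L_0(N)$ is given for each cusped hyperbolic $3$-manifold $N$, and let $\caln(N)$ denote the set of manifolds $N(s)$ given by filling coefficients $s\in\cals(L(N))$. For closed $N$, set $\caln(N)=\{N\}$. Then for every $V$, finitely many of the sets $\caln(N)$ contain all the hyperbolic $3$-manifolds of volume at most $V$.
\end{lemma}

\begin{proof}
There are only countably many hyperbolic $3$-manifolds, say $N_1,N_2,\dots$. If the assertion is false, we may choose manifolds $M_n\notin\caln(N_1)\cup\dots\cup\caln(N_n)$ of volume at most $V$. By \ref{jt}, and since $N\in\caln(N)$ for every $N$, a single set $\caln(N_l)$ contains $M_n$ for infinitely many $n$. This is a contradiction.
\end{proof}

\begin{theorem}\label{separation}
For every $V>0$ there are constants $A$ and $m$ such that:
\begin{enumerate}
\item if $0<\epsilon\le1/2$, any subinterval of $[0,V]$ of length $\epsilon^A$ contains the volumes of at most $m$ hyperbolic $3$-manifolds of systole at least $\epsilon$; and
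\item if $D\ge2$, any subinterval of $[0,V]$ of length $D^{-A}$ contains the volumes of at most $m$ hyperbolic $3$-manifolds whose trace fields have degree at most $D$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Lemma \ref{cover}, taking $L(N)$ at least as large as the constant $L$ of Theorem \ref{fillings} and, for Assertion (2), that of \ref{jeon}. It suffices to prove each assertion for the manifolds in one set $\caln(N)$, with $N$ cusped.

Suppose that $N(s)\in\caln(N)$ has systole at least $\epsilon$. By \ref{nz facts}(c) and Lemma \ref{estimates}(1), each finite entry $s_j$ gives a closed geodesic of length $\asymp|s_j|^{-2}$. Hence $|s_j|=O(\epsilon^{-1/2})$. Since $\epsilon\le1/2$, there is a constant $b$, depending only on $N$, such that $T=\epsilon^{-b}$ exceeds both $L(N)$ and the norms of the finite entries. Assertion (1) now follows from Theorem \ref{fillings}.

Suppose instead that the trace field of $N(s)$ has degree at most $D$. Let $s_j=(p,q)$ be a finite entry, and let $\lambda$ be the exponential of the complex length of the corresponding core geodesic. Then $|\lambda|\ne1$. Since $\lambda+\lambda^{-1}+2$ is the square of a trace, $\lambda$ is an algebraic number of degree at most $2D$. By Dobrowolski's theorem \cite{dobrowolski}, a non-zero algebraic number of degree $d$ which is not a root of unity has height at least $c\,d^{-2}$, for an absolute constant $c>0$. The two basis curves of the cusp are homotopic in the solid torus to the $(\pm q)$-th and $(\mp p)$-th powers of the core, so $e^{u_j}=\lambda^{\pm q}$ and $e^{v_j}=\lambda^{\mp p}$. By \ref{jeon} it follows that
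$$\max(|p|,|q|)\cdot c\,(2D)^{-2}\le C.$$
Hence $|s_j|=O(D^2)$, and Assertion (2) follows from Theorem \ref{fillings}, applied with $T=D^b$ for a suitable constant $b$.
\end{proof}

\begin{theorem}\label{gromov}
For every $V>0$ there is an integer $m$ such that no number $v\le V$ is the volume of more than $m$ hyperbolic $3$-manifolds.
\end{theorem}

\begin{proof}
Take $m$ as in Theorem \ref{separation}(1). If $m+1$ manifolds had volume $v$, we could choose $\epsilon$ smaller than all their systoles and obtain a contradiction.
\end{proof}

Since disconnected manifolds have been allowed, the theorem also restricts the additive structure of the set of volumes.

\begin{corollary}
For every $V>0$ there is a bound on the number of ways in which a number $v\le V$ can be written as a sum of volumes of connected hyperbolic $3$-manifolds. There is also a bound on the length of an arithmetic progression of volumes in $[0,V]$.
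\end{corollary}

\begin{proof}
Distinct unordered sums give distinct disjoint unions of volume $v$, so the first assertion follows from Theorem \ref{gromov}. An arithmetic progression $v_1<\dots<v_{2l}$ in $[0,V]$ gives $l$ expressions $v_j+v_{2l+1-j}$ for a single number which is at most $2V$.
\end{proof}

Finally, I return to the manifolds considered in \cite{shalen}.

\begin{corollary}
For every positive $\mu<\log3$ there are constants $A$ and $m$ with the following property. Among the hyperbolic $3$-manifolds for which $\mu$ is not a Margulis number, at most $m$ have any given volume; and for every $D\ge2$, at most $m$ have a trace field of degree at most $D$ and a volume in any given interval of length $D^{-A}$.
\end{corollary}

\begin{proof}
By \cite{bounds} (see also \cite[Section 9]{shalen}) there is a number $V$ such that $\mu$ is a Margulis number for every hyperbolic $3$-manifold of volume greater than $V$. Now apply Theorems \ref{gromov} and \ref{separation}.
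\end{proof}

\end{document}
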